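\documentclass{article}
\usepackage{geometry}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Xc}{\mathcal{X}}
\newcommand{\eps}{\varepsilon}
\newcommand{\adp}{{\alpha_0}}
\newcommand{\jy}{\langle y\rangle}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\osc}{osc}

\title{Non-existence and blow-up for Nash systems\\ with superquadratic gradient terms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
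\maketitle

\begin{abstract}
We consider the systems of viscous Hamilton--Jacobi equations that describe Nash
equilibria of stochastic differential games, with a Hamiltonian of growth $\gamma$.
They are known to be classically solvable when $\gamma\le2$, and a single equation
is solvable for every $\gamma$. We prove that solvability fails for systems for
every $\gamma>2$. The stationary two-player system on a circle has no solution for
an open set of smooth data, and the game has no equilibrium in integrable feedbacks.
Solutions of the parabolic system with smooth data can blow up in finite time on the
torus, and with three players they can become discontinuous. Interior maximal
regularity fails for two players, and interior H\"older estimates of any order fail
for three. For two players in dimension one we obtain a universal H\"older estimate,
with the optimal exponent $\frac{\gamma-2}{\gamma-1}$.
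\end{abstract}
\noindent
{\footnotesize \textbf{AMS-Subject Classification}. 35B44, 35B65, 35J47, 35K58, 49N70, 91A15}

\section{Introduction}

This paper is about existence and regularity for the elliptic and parabolic
\emph{Nash systems}
\begin{align}
-\Delta u^i+\Hc^i(Du)+u^i&=f^i(x), \label{eq:ell}\\
\partial_tu^i-\Delta u^i+\Hc^i(Du)&=f^i(t,x), \label{eq:par}
\end{align}
where $i=1,\dots,n$, the variable $x$ ranges over $\R^N$ or a flat torus, and
\[
\Hc^i(Du)=H(\partial_iu^i)+\sum_{j\ne i}H'(\partial_ju^j)\,\partial_ju^i,
\qquad \partial_j=e_j\cdot D .
\]
Here $e_1,\dots,e_n\in\R^N$ are given, and the model Hamiltonian is
\begin{equation}\label{eq:model}
H(p)=\frac{|p|^\gamma}{\gamma},\qquad\gamma>2 .
\end{equation}

The unknowns are the equilibrium costs of a game. The state follows
$dX_t=\sum_ja_je_j\,dt+\sqrt2\,dB_t$, where $B$ is a Brownian motion. Player $i$
chooses the feedback $a_i$ and pays $L(a_i)+f^i$ per unit time, with
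$L(a)=\sup_p\{-ap-H(p)\}$. At equilibrium $a_i=-H'(\partial_iu^i)$. System
\eqref{eq:ell} corresponds to an infinite horizon with discount rate one, and
\eqref{eq:par} to a finite horizon with time reversed. We consider the two standard
configurations:
\begin{itemize}
\item \emph{common state}: $N=1$ and $e_i=1$ for all $i$;
\item \emph{private states}: $N=n$ and $(e_i)$ is the canonical basis. This is the
system underlying Mean Field Games \cite{CDLL}.
\end{itemize}

For a single equation, superquadratic growth is no obstacle to interior regularity.
Lipschitz estimates go back to P.-L. Lions \cite{Lions}. Dall'Aglio and Porretta
\cite{DP} showed that even weak subsolutions are H\"older continuous, with exponent
\[
\adp=\frac{\gamma-2}{\gamma-1}.
\]
Lions' conjecture on maximal $L^q$-regularity was proved by Cirant and Goffi
\cite{CG}. Cirant and Verzini \cite{CV} then derived from a Liouville theorem the
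interior estimates in $C^{0,\alpha}$, $\alpha>\adp$, and in $W^{2,q}$, for
$f\in L^q$ and $q>N/\gamma'$. The parabolic and endpoint cases are treated in
\cite{Cirant,Kong,KZ}. The last problem proposed in the introduction of \cite{CV} is
H\"older regularity for \emph{systems} of Hamilton--Jacobi equations.

For Nash systems, the theory stops at quadratic growth. Bounded controls, or
Lipschitz Hamiltonians, are covered by classical arguments \cite{Friedman,CDLL}. When
$\gamma\le2$ one has $|\Hc^i(Du)|\le C(1+|Du|)(1+|Du^i|)$, and for Hamiltonians with
this kind of structure Bensoussan and Frehse \cite{BF84,BF02} obtained H\"older
estimates and smooth solutions. See \cite{BBF,XZ,Jackson,CR} for later developments.
Quadratic growth is a natural barrier for general systems. However, each equation in
\eqref{eq:ell} or \eqref{eq:par} is a scalar Hamilton--Jacobi equation with a drift,
and it obeys the maximum principle. One could therefore hope that the scalar theory
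carries over to $\gamma>2$. To our knowledge, neither a general existence theorem nor a
counterexample was available in this range.

We show that the scalar theory does not carry over, and that $\gamma=2$ is the exact
threshold.

\smallskip

Our standing assumption is that, for some $\gamma>2$,
\begin{equation}\tag{Ass$_H$}\label{eq:assH}
H\in C^1(\R)\text{ is convex},\qquad H\ge H(0)=0,\qquad
\lim_{|p|\to\infty}\frac{H'(p)}{|p|^{\gamma-2}p}=1 .
\end{equation}
Besides \eqref{eq:model}, this allows smooth and uniformly convex Hamiltonians such as
$\frac1\gamma\big((1+p^2)^{\gamma/2}-1\big)$. For functions of one variable we write
\[
\Fc(U,V)=-U''+H(U')+H'(V')U' .
\]
With two players and a common state, \eqref{eq:ell} then becomes
\begin{equation}\label{eq:two}
\Fc(U,V)+U=f^1,\qquad \Fc(V,U)+V=f^2 .
\end{equation}

The first result says that \eqref{eq:two} may have no solution, even though there is
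no boundary.

\begin{theorem}\label{thm:nonex}
Assume \eqref{eq:assH}. There exists $M_0=M_0(H)$ with the following property. Let
$M\ge M_0$, and let $\T$ be a circle containing two disjoint closed arcs $J_1,J_2$, of
length at least $3M$ and at distance at most $1$ from each other. Let
$\theta\in C^\infty(\T;[0,1])$ be equal to $1$ on $J_1$ and to $0$ on $J_2$. If
\[
\|f^1-M\theta\|_\infty\le1,\qquad \|f^2-M(1-\theta)\|_\infty\le1,
\]
then \eqref{eq:two} has no solution $U,V\in W^{2,1}(\T)$. Moreover, whatever the
initial state, the game has no Nash equilibrium in the class of feedbacks
$a_1,a_2\in L^1(\T)$.
\end{theorem}

If instead $1<\gamma\le2$, then \eqref{eq:two} is solvable on every circle for all
bounded data (Remark \ref{rem:sub}). Adding players with $f^i=0$, for whom $u^i=0$ by
the maximum principle, extends the non-existence of solutions to any $n\ge2$. Note that
the noise is nondegenerate, and that each player has a unique pointwise optimal control,
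which does not depend on the control of the other. The obstruction is a loss of
regularity.

The second result is finite-time blow-up, on $\T^n=(\R/\mathbb Z)^n$.

\begin{theorem}\label{thm:blow}
Let $H$ be as in \eqref{eq:model}, and consider $n\ge2$ players with private states. For
every $T>0$ there exist $f\in C^\infty([0,\infty)\times\T^n;\R^n)$ and a bounded solution
$u\in C^\infty([0,T)\times\T^n;\R^n)$ of \eqref{eq:par}, with $u(0,\cdot)=0$, such that
\[
\|\partial_1u^1(t,\cdot)\|_\infty\to\infty\qquad\text{as }t\uparrow T .
\]
In particular, this Cauchy problem has no solution with bounded gradient on $[0,T]$. In
the region $|x_1-x_2|\le1/8$ the costs $f^i$ vanish to infinite order at $t=T$, and there
are $c,c'>0$ such that, as $t\uparrow T$,
\[
u^1(t,x)\to-c\,(x_1-x_2)_-^{\adp}
\qquad\text{and, if $n\ge3$,}\qquad
u^3(t,x)\to c'\sign(x_1-x_2).
\]
For $n=2$ the game is symmetric, that is, $f^2(t,x_1,x_2)=f^1(t,x_2,x_1)$.
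\end{theorem}

The construction also gives blow-up for two players with a common state. Next, we turn
to the question of \cite{CV}. The local estimates of that paper fail for Nash systems,
already with zero right-hand side.

\begin{theorem}\label{thm:local}
Let $H$ be as in \eqref{eq:model}, and consider $n\ge2$ players with private states, or
two players with a common state. There is a family $(u_\ell)_{0<\ell\le1}$ of smooth
solutions of
\[
-\Delta u^i+\Hc^i(Du)=0\qquad\text{in }\R^N,
\]
bounded in $L^\infty_{\rm loc}$, such that $(u^1_\ell)$ is unbounded in $W^{2,1}(B_1)$
and in $C^{0,\alpha}(B_1)$ for every $\alpha>\adp$. If $n\ge3$, then
$u^3_\ell\to c'\sign(x_1-x_2)$ pointwise as $\ell\to0$, with $c'>0$. Hence bounded smooth
solutions admit no interior modulus of continuity.
\end{theorem}

For two players on the line, the Dall'Aglio--Porretta exponent survives, although the
Hamiltonians $\Hc^i$ change sign and no linear combination of them is coercive.

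\begin{theorem}\label{thm:holder}
Assume \eqref{eq:assH}. Let $I$ be an interval with $|I|\le1$, let
$U,V\in W^{2,1}(I)$, and set $F=|\Fc(U,V)|+|\Fc(V,U)|$. Then
\[
\int_I\big(|U'|+|V'|\big)\le C\Big(|I|^{\adp}+|I|^{1/\gamma'}\|F\|_{L^1(I)}^{1/\gamma}\Big),
\qquad C=C(H).
\]
\end{theorem}

Since $1/\gamma'>\adp$, this is a $C^{0,\adp}$ estimate. By Theorem \ref{thm:local}, the
exponent is optimal even when $F=0$.

\smallskip

Theorems \ref{thm:blow} and \ref{thm:local} rest on an entire solution of the
homogeneous system that grows like $|x|^{\adp}$. The Liouville theorem used in
\cite{CV} thus has no analogue for two players. On each half-line one player dominates,
and his cost resembles the steady states responsible for \emph{boundary} gradient blow-up
in the scalar Dirichlet problem \cite{QS}. The opponent plays the role of the boundary.
Theorem \ref{thm:nonex} has a different proof. We show that each player's cost is bounded,
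independently of $M$, at the endpoints of the arc he prefers. The costs must then
oscillate by about $M$ between the two arcs, which Theorem \ref{thm:holder} forbids.

Some negative results of a different nature were known. For deterministic games, Bressan
and Shen \cite{BS} found that the first order system loses hyperbolicity when the players
pull in opposite directions, and Bressan and Priuli \cite{BP} gave counterexamples for
infinite horizon games with conflicting interests. The counterexample of Frei and dos Reis
\cite{FR} concerns a non-Markovian quadratic system. Heinz's counterexample to gradient
bounds (see \cite{XZ}) does not have the Nash structure. In Theorem \ref{thm:blow} we use
Borel's summation of a formal series, with coefficients that are flat in time as in
Tychonoff's example. Absorbing the error of an approximate singular solution into a regular
force is a strategy used in fluid dynamics by C\'ordoba and Mart\'inez-Zoroa \cite{CMZ}.

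\smallskip

Two questions are left open. The running cost in Theorem \ref{thm:blow} depends on time and
is produced by the construction, and we do not know whether blow-up occurs with $f=0$ and
large initial data. Also, Theorem \ref{thm:nonex} is one-dimensional. For private states and
data depending on $x_1-x_2$, the argument only excludes solutions that depend on $x_1-x_2$
as well.

\bigskip

\textbf{Notations.}
\begin{itemize}
\item $g=\gamma-1>1$; \quad $\gamma'=\gamma/g=1+1/g$; \quad $\adp=1-1/g\in(0,1)$;
\item $\jy=(1+y^2)^{1/2}$; \quad $x_-=\max\{-x,0\}$; \quad $\check h$ is the function $h$
composed with $x\mapsto-x$;
\item $C,c$ are positive constants that may change at each occurrence, and $v\approx w$
means $cw\le v\le Cw$. Bounds on $f^i$ are understood almost everywhere.
\end{itemize}

\section{Preliminaries}

We begin with the maximum principle for \eqref{eq:two}.

\begin{lemma}\label{lem:max}
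Let $f^i\in L^\infty(\T)$, and let $U,V\in W^{2,1}(\T)$ solve \eqref{eq:two}. If $V$ has a
local maximum at $x_0$ and $f^2\le k$ near $x_0$, then $V(x_0)\le k$. Moreover,
\[
\inf f^1\le U\le\sup f^1,\qquad \inf f^2\le V\le \sup f^2,\qquad U+V\ge\inf(f^1+f^2).
\]
\end{lemma}
\begin{proof}
The function $H(V')+H'(U')V'$ is continuous and vanishes at $x_0$. If $V(x_0)>k$, then
$V''>0$ a.e.\ near $x_0$, which is impossible. Minima, and the extrema of $U$, are treated in
the same way. Finally, $pH'(p)-H(p)\ge0$ by convexity, so $S=U+V$ satisfies
\[
S''\le\big(H'(U')+H'(V')\big)S'+S-f^1-f^2 .
\]
The same argument applies at a minimum point of $S$.
\end{proof}

We recall a standard fact on one-dimensional diffusions (see \cite[Sec.~5.5]{KS} and
\cite[Ch.~4]{IM}). For $b\in L^1(\T)$, the equation $dX_t=b(X_t)dt+\sqrt2\,dB_t$ has a global
weak solution, unique in law. For $h$ bounded below,
\[
\mathbb E_x\int_0^\infty e^{-t}h(X_t)\,dt=\int_\T G_b(x,y)h(y)\,dy,
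\]
where $G_b$ is the Green function of $-\partial_x^2-b\,\partial_x+1$ on $\T$, which is
continuous and strictly positive. If $h\in L^1(\T)$, this is the unique $W^{2,1}$ solution of
$-u''-bu'+u=h$.

The cost of player $i$ is obtained with $b=a_1+a_2$ and $h=L(a_i)+f^i$. A pair
$a_1,a_2\in L^1(\T)$ is a \emph{Nash equilibrium from $x_0$} if neither player can lower his
cost at $x_0$ by switching to another feedback in $L^1(\T)$.

\begin{lemma}\label{lem:nash}
Let $f^i\in L^\infty(\T)$. If $(a_1,a_2)$ is a Nash equilibrium from some $x_0$, then the
costs $U,V$ belong to $W^{2,1}(\T)$ and solve \eqref{eq:two}.
\end{lemma}
\begin{proof}
The zero feedback has finite cost, so $U(x_0)<\infty$. Hence $L(a_1)\in L^1$ and
$U\in W^{2,1}$. Let $\tilde a=-H'(U')$, and let $\tilde U$ be the cost of player $1$ for the pair
$(\tilde a,a_2)$. Since $L(\tilde a)+\tilde aU'=-H(U')$, the difference $w=U-\tilde U$ solves
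\[
-w''-(\tilde a+a_2)w'+w=L(a_1)+a_1U'+H(U')\ge0 .
\]
As $w(x_0)\le0$ and the Green function is positive, the right-hand side vanishes a.e. This means
that $a_1=-H'(U')$. Likewise $a_2=-H'(V')$, and \eqref{eq:two} follows.
\end{proof}

\begin{remark}\label{rem:sub}
If \eqref{eq:assH} holds with $1<\gamma\le2$, then \eqref{eq:two} has a $W^{2,\infty}$ solution
for all $f^i\in L^\infty(\T)$. This is part of the Bensoussan--Frehse theory, and in dimension one
the proof is short. By Lemma \ref{lem:max}, solutions are bounded and satisfy
\[
\big|\big(\log(1+|U'|)\big)'\big|+\big|\big(\log(1+|V'|)\big)'\big|\le C(1+|U'|+|V'|).
\]
Let $I$ be an interval between two consecutive zeros of $U'$, so that $\int_I|U'|\le\osc U$. Up to
the first zero of $V'$ in $I$ (on all of $I$, if there is none), the integral of $|V'|$ is at most
$\osc V$. At any later point of $I$, integrating the inequality from the preceding zero of $V'$
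gives $|V'|\le C$. Thus $\int_I|V'|\le C$, and the inequality gives $|U'|\le C$ on $I$. The same
holds for $V'$. These bounds are uniform when $H$ and $f$ are multiplied by $s\in[0,1]$, so the
Leray--Schauder theorem applies.
\end{remark}

In the rest of this section $H$ is given by \eqref{eq:model}. If $P=U'>0$ and $Q=-V'>0$, the
equations $\Fc(U,V)=\Fc(V,U)=0$ read
\begin{equation}\label{eq:ode}
P'=P\Big(\frac A\gamma-B\Big),\qquad Q'=Q\Big(A-\frac B\gamma\Big),\qquad A=P^g,\quad B=Q^g .
\end{equation}

\begin{lemma}\label{lem:profile}
The solution of \eqref{eq:ode} with $P(0)=Q(0)=1$ is global, positive and smooth, and $Q=\check P$.
For $y\ge0$,
\begin{equation}\label{eq:asym}
B\approx\jy^{-1},\qquad A\approx\jy^{-\gamma},\qquad \frac1{B(y)}=\frac y{\gamma'}+h(y),
\quad\text{with }|h^{(j)}|\le C_j\jy^{-j}\text{ for }j\ge0 .
\end{equation}
Moreover, $|k^{(j)}|\le C_j\,k\,\jy^{-j}$ on $\R$ whenever $k$ is a real power of $P$, $Q$ or $A+B$.
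\end{lemma}
\begin{proof}
Positivity and symmetry follow from uniqueness. We compute
\begin{equation}\label{eq:logs}
\Big(\log\frac BA\Big)'=\frac g{\gamma'}(A+B),\qquad
\big(\log(A+B)\big)'=\frac{A-B}{\gamma'},\qquad
(\log AB)'=(\gamma+1)\frac{A-B}{\gamma'} .
\end{equation}
For $y>0$ we get $B>A$, so $A+B$ decreases and the solution is global. Next,
\[
\Big(\frac1{A+B}\Big)'=\frac1{\gamma'}\,\frac{B-A}{B+A}
\]
is positive, increasing and bounded for $y>0$. Hence $B\approx A+B\approx\jy^{-1}$. By
\eqref{eq:logs}, $AB/(A+B)^{\gamma+1}$ is constant, so $A\approx B^\gamma$. The bounds on the
derivatives of $k$ follow by induction from \eqref{eq:ode} and $A,B\le C\jy^{-1}$. Finally,
$h'=-gA/B$, and $A/B\approx\jy^{-g}$ is integrable on $(0,\infty)$.
\end{proof}

In particular, $P\approx\jy^{-\gamma'}$ for $y\ge0$, while $P\sim(\gamma'/|y|)^{1/g}$ as
$y\to-\infty$. Define
\[
U_*(y)=-\int_y^\infty P,\qquad W_*(y)=\int_0^y(A+B)^{\gamma'},
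\]
and, for $\ell>0$,
\[
U_\ell(x)=\ell^{\adp}U_*(x/\ell),\qquad V_\ell=\check U_\ell,\qquad W_\ell(x)=W_*(x/\ell).
\]
By \eqref{eq:ode}, \eqref{eq:logs} and scaling,
\begin{equation}\label{eq:steady}
\Fc(U_\ell,V_\ell)=\Fc(V_\ell,U_\ell)=0,\qquad -W_\ell''+\big(H'(U_\ell')+H'(V_\ell')\big)W_\ell'=0 .
\end{equation}
The function $W_*$ is odd and bounded, and $|U_*|\le C\jy^{\adp}$. Thus these functions are locally
bounded, uniformly in $\ell\le1$, and there are $c,c'>0$ such that
\begin{equation}\label{eq:limits}
U_\ell(x)\to-c\,x_-^{\adp},\qquad W_\ell(x)\to c'\sign x\qquad\text{as }\ell\to0 .
\end{equation}

\begin{remark}\label{rem:lift}
Let $U,V,W$ be functions of $t$ and one space variable, and set
\begin{gather*}
F^1=\partial_tU+\Fc(U,V),\qquad F^2=\partial_tV+\Fc(V,U),\\
F^3=\partial_tW-W_{xx}+\big(H'(U_x)+H'(V_x)\big)W_x .
\end{gather*}
Let $\lambda=2^{1/g}$. Evaluating at $(2t,x_1-x_2)$, define
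\[
u=(\lambda U,\lambda V,W,0,\dots,0),\qquad f=2(\lambda F^1,\lambda F^2,F^3,0,\dots,0),
\]
where only the first two entries are kept if $n=2$. Then $u$ solves \eqref{eq:par} with private
states. Indeed, $\partial_ju^j=0$ for $j\ge3$, the function $H'$ is odd, $\lambda^g=2$, and $\Delta$
acts on functions of $z=x_1-x_2$ as $2\partial_z^2$.
\end{remark}

\section{Proof of Theorems \ref{thm:nonex} and \ref{thm:holder}}

We first prove the H\"older estimate, by means of an explicit Lyapunov function for the system solved
by the derivatives.

\begin{proof}[Proof of Thm.~\ref{thm:holder}]
Let $p_1=U'$, $p_2=V'$, $Z=|p_1|+|p_2|$ and $A_i=|p_i|^{\gamma-2}p_i$. Given $\eps>0$, by
\eqref{eq:assH} there is $Z_0\ge1$ such that, a.e.\ on $\{Z\ge Z_0\}$ and for $\{i,j\}=\{1,2\}$,
\[
p_i'=p_i\Big(\frac{A_i}\gamma+A_j\Big)+E_i,\qquad |E_i|\le\eps Z^\gamma+F .
\]
Set $b=A_1+A_2$, $d=A_1-A_2$ and $\kappa=(\gamma+1)/g$. Since $A_i'=g|p_i|^{\gamma-2}p_i'$, we obtain
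\begin{equation}\label{eq:bd}
b'=-\frac{g^2}{2\gamma}(d^2-\kappa b^2)+\tilde E_1,\qquad d'=\frac g\gamma\,bd+\tilde E_2,
\qquad|\tilde E_i|\le CZ^{\gamma-2}(\eps Z^\gamma+F).
\end{equation}
Consider
\[
G(b,d)=-b\,\Theta^{-\frac{1+\adp}2},\qquad \Theta=d^2+\frac\kappa\adp\,b^2\approx Z^{2g}.
\]
It satisfies $|G|\le CZ^{2-\gamma}$ and $|\nabla G|\le CZ^{3-2\gamma}$. Along any curve $(b,d)\ne0$,
\[
G'=\Theta^{-\frac{3+\adp}2}\Big[-(d^2-\kappa b^2)\,b'+(1+\adp)\,bd\,d'\Big].
\]
The principal part of \eqref{eq:bd} contributes to the bracket the quartic
\[
\frac{g^2}{2\gamma}(d^2-\kappa b^2)^2+(1+\adp)\frac g\gamma\,b^2d^2\ge c\,\Theta^2 .
\]
Since $\Theta^{(1-\adp)/2}\approx Z$, we can fix $\eps$ so small that
\[
G'\ge cZ-CZ^{1-\gamma}F\quad\text{and}\quad|Z'|\le C(Z^\gamma+F)\qquad\text{a.e.\ on }\{Z\ge Z_0\}.
\]
Let $R\ge Z_0$, and let $\chi$ be smooth and nondecreasing, with $\chi=0$ on $[0,1]$ and $\chi=1$ on
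$[2,\infty)$. Then $|\chi(Z/R)G|\le CR^{2-\gamma}$ and
\[
\big(\chi(Z/R)\,G\big)'\ge cZ-CR-CR^{1-\gamma}F\qquad\text{a.e.\ in }I .
\]
Integrating,
\[
\int_IZ\le C\big(R^{2-\gamma}+R|I|+R^{1-\gamma}\|F\|_{L^1(I)}\big).
\]
It remains to choose $R=Z_0|I|^{-1/g}+\big(\|F\|_{L^1(I)}/|I|\big)^{1/\gamma}$.
\end{proof}

To prove Theorem \ref{thm:nonex}, we assume by contradiction that $U,V\in W^{2,1}(\T)$ solve
\eqref{eq:two}. By Lemma \ref{lem:max},
\begin{equation}\label{eq:bounds}
-1\le U,V\le M+1,\qquad U+V\ge M-2 .
\end{equation}
On $J_1$ we have $f^1\ge M-1$ and $f^2\le1$. Writing $p=U'$ and $r=-V'$, we deduce that
\begin{equation}\label{eq:plateau}
-p'\ge-H(p)-H'(-r)\,p-2,\qquad -r'\ge H(-r)-H'(p)\,r+V-1\qquad\text{a.e.\ in }J_1 .
\end{equation}
The next lemma is the main step. It shows that on $J_1$, up to a constant, the loss of player $2$ is at
most a fixed fraction $\eta<1$ of the gain of player $1$.

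\begin{lemma}\label{lem:gain}
There exist $K\ge2$ and $K_1>0$, depending only on $H$, with the following property. If $V$ is monotone
and $V\ge K$ on an arc $I\subset J_1$, then
\[
|I|\le M+3\qquad\text{and}\qquad\max_IV\le K_1\big(1+\min_IV\big).
\]
\end{lemma}
\begin{proof}
The reflection $x\mapsto-x$ replaces $H$ by $H(-\,\cdot)$, which also satisfies \eqref{eq:assH}. So we
may assume that $I=[x_0,x_2]$ and $r\ge0$ on $I$.

Let $\eta=(2/3)^{1/g}<1$ and $c_0=\frac34g\eta^{g-1}$. By \eqref{eq:assH} and $1/\gamma<1/2$, there is
$p_*\ge1$ such that, for all $p\ge p_*$ and $r\ge0$,
\[
-H(p)-H'(-r)\,p-2\ \ge\ \tfrac34\,p\big(r^g-(\eta p)^g\big)\ \ge\ c_0\,p^g(r-\eta p).
\]
The last step uses the convexity of $s\mapsto s^g$. Hence \eqref{eq:plateau} gives
\begin{equation}\label{eq:large}
-p'\ge c_0\,p^g(r-\eta p)\qquad\text{a.e.\ on }I\cap\{p\ge p_*\}.
\end{equation}
Where $p\le p_*+1$ we have $H'(p)\le H'(p_*+1)$. For $K$ large and some $c_1=c_1(H)>0$,
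\eqref{eq:plateau} then gives
\[
-r'\ge c_1r^\gamma+K/2\qquad\text{a.e.\ on }I\cap\{p\le p_*+1\}.
\]
Therefore, on any interval $I'\subset I$ where $p\le p_*+1$,
\[
|I'|\le\int_0^\infty\frac{ds}{c_1s^\gamma+K/2},\qquad
\int_{I'}r\le\int_0^\infty\frac{s\,ds}{c_1s^\gamma+K/2}.
\]
Since $\gamma>2$, both integrals tend to zero as $K\to\infty$. Let $C_0=c_0(p_*+1)^\gamma$, and fix $K$
so that both are less than $\min\{1,1/C_0\}$.

Let $x_1$ be the smallest point of $I$ such that $p\le p_*+1$ on $(x_1,x_2]$. Then
\begin{equation}\label{eq:last}
x_2-x_1\le1,\qquad V(x_1)-V(x_2)\le1 .
\end{equation}
If $x_1=x_0$, we are done. Otherwise $p(x_1)\ge p_*+1$, and we claim that $p>p_*$ on $[x_0,x_1]$. If not,
there is an interval $I'$ on which $p$ goes from $p_*$ up to $p_*+1$, staying between these values. On
$I'$ we have $p'\le C_0$ by \eqref{eq:large}. So $|I'|\ge1/C_0$, against the choice of $K$.

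By the claim and \eqref{eq:bounds},
\[
x_1-x_0\le\int_{x_0}^{x_1}p\le M+1-U(x_0)\le\min\{M+2,\ V(x_0)+3\}.
\]
Together with \eqref{eq:last}, this gives $|I|\le M+3$. Moreover, we can divide \eqref{eq:large} by $p^g$
and integrate:
\[
c_0\int_{x_0}^{x_1}(r-\eta p)\le\frac{p(x_1)^{2-\gamma}-p(x_0)^{2-\gamma}}{\gamma-2}\le\frac1{\gamma-2}.
\]
Thus $V(x_0)-V(x_1)\le\eta\,(V(x_0)+3)+C$. Since $\eta<1$, the conclusion follows from \eqref{eq:last}.
\end{proof}

\begin{proof}[End of the proof of Thm.~\ref{thm:nonex}]
By Lemma \ref{lem:max}, $V$ has no local maximum above the level $1$ in the interior of $J_1$. So, on any
subarc of $J_1$ where $V\ge K$, the function $V$ is monotone on each side of a minimum point. If $V\ge K$
on the whole of $J_1$, Lemma \ref{lem:gain} gives $3M\le2M+6$, which is false for $M>6$. Hence $V<K$
somewhere in $J_1$.

Let $x_0$ be an endpoint of $J_1$. If $V(x_0)>K$, then $V$ is monotone between $x_0$ and the first point
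of $J_1$ at which $V=K$, and Lemma \ref{lem:gain} applies there. In any case
\[
V(x_0)\le K_2:=\max\{K,\,K_1(1+K)\},
\]
so $U(x_0)\ge M-2-K_2$ by \eqref{eq:bounds}. Exchanging the players, we find that $U\le K_2$ at the
endpoints of $J_2$.

Now apply Theorem \ref{thm:holder} on an arc of length at most $1$ that joins $J_1$ to $J_2$. Since
$F=|f^1-U|+|f^2-V|\le2M+4$, we obtain
\[
M-2-2K_2\le C\big(1+(2M+4)^{1/\gamma}\big).
\]
The constants depend only on $H$, so this is impossible for $M$ large. The statement on equilibria
follows from Lemma \ref{lem:nash}.
\end{proof}

\section{Proof of Theorems \ref{thm:blow} and \ref{thm:local}}

From now on $H$ is given by \eqref{eq:model}.

\begin{proof}[Proof of Thm.~\ref{thm:local}]
For a common state take $u_\ell=(U_\ell,V_\ell)$. For private states apply Remark \ref{rem:lift} to
$(U_\ell,V_\ell,W_\ell)$. These are solutions by \eqref{eq:steady}, and their limits are given by
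\eqref{eq:limits}. The function $x_-^{\adp}$ is not $C^{0,\alpha}$ near $0$ for any $\alpha>\adp$, and its
derivative is not of bounded variation. Hence $(u^1_\ell)$ cannot be bounded in $C^{0,\alpha}(B_1)$ or in
$W^{2,1}(B_1)$.
\end{proof}

To prove Theorem \ref{thm:blow} we let the scale $\ell$ collapse in finite time, and we correct the
steady states until the error becomes smooth. We place the singular time at $t=0$ and work on the strip
$\{-1\le t<0,\ |x|\le1\}$. Set
\[
\tau=-t,\qquad \ell=e^{-1/\tau},\qquad \rho=(x^2+\ell^2)^{1/2},\qquad \mu=\frac\ell\rho,\qquad
\eps=\frac{\rho^2}{\tau^2},\qquad \Dc=\tau^2\partial_t ,
\]
so that $\Dc\ell=-\ell$. We call a function \emph{flat} if all its derivatives tend to zero as $t\to0$,
uniformly in $x$.

Given a positive weight $w$, let $S(w)$ be the space of smooth functions $k$ on the strip such that
\[
|\Dc^i\partial_x^jk|\le C_{ij}\,w\,\rho^{-j}\qquad\text{for all }i,j\ge0 .
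\]
The following rules are direct consequences of the chain and product rules.
\begin{itemize}
\item $S(w)S(w')\subset S(ww')$, $\ \partial_xS(w)\subset S(w/\rho)$ and
$\partial_tS(w)\subset S(w/\tau^2)=S(w\eps/\rho^2)$.
\item Each power of $\tau$, $\ell$ or $\rho$ belongs to the class having itself as weight.
\item If $|k^{(j)}(y)|\le C_jw(y)\jy^{-j}$ for all $j$, then $k(x/\ell)\in S(w(x/\ell))$.
\item If $k\in S(w/\rho)$, and on each side of $x=0$ one has $w\approx c(t)\rho^s$ with $s>0$, then
$\int_0^xk\in S(w)$.
\end{itemize}

Let $U_0=U_{\ell(t)}$, $p_0=\partial_xU_0$, $A_0=p_0^g$ and $B_0=\check A_0$. By Lemma \ref{lem:profile},
$p_0^s\in S(p_0^s)$ for all real $s$. The next table records the sizes of these functions, and its last
column defines a weight $m$:
\begin{equation}\label{eq:table}
\begin{array}{c|cccc}
 & p_0\approx & A_0\approx & B_0\approx & m=\\ \hline
x\le0 & \rho^{-1/g} & 1/\rho & \mu^g/\rho & \mu^{\adp}\\
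x\ge0 & \mu\rho^{-1/g} & \mu^g/\rho & 1/\rho & 1
\end{array}
\end{equation}
It follows that
\begin{equation}\label{eq:weights}
B_0\,\check m\le C\,\frac m\rho,\qquad
\rho\,p_0\,m\approx\begin{cases}\ell^{\adp}&\text{for }x\le0,\\ \ell^{\adp}\mu^{1/g}&\text{for }x\ge0.\end{cases}
\end{equation}

We look for a solution of the form
\begin{equation}\label{eq:ansatz}
U=U_0+\int_0^xp_0\,\phi,\qquad V=\check U,\qquad|\phi|\le\tfrac12 .
\end{equation}
With the notation of Remark \ref{rem:lift}, $F^2=\check F^1$. Since
$\partial_xp_0=p_0(A_0/\gamma-B_0)$, we have $F^1=p_0\Rc(\phi)$, where
\[
\Rc(\phi)=\frac{\partial_tU_0}{p_0}+\frac1{p_0}\,\partial_t\!\int_0^xp_0\phi-\phi_x
+(1+\phi)\Big[\frac{A_0}\gamma\big((1+\phi)^g-1\big)-B_0\big((1+\check\phi)^g-1\big)\Big].
\]
The principal linear part of $-\Rc$ is
\[
\Lc\psi=\psi_x-\frac g\gamma A_0\psi+gB_0\check\psi .
\]
By \eqref{eq:weights}, $\Lc$ maps $S(m\eps^k)$ into $S(m\eps^k/\rho)$. Let $\Xc_k$ be the set of functions
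in $S(m\eps^k)$ that vanish where $\eps\ge1$.

\begin{lemma}\label{lem:res}
We have $\Rc(0)\in S(m\eps/\rho)$. If $k\ge1$, $\phi\in\Xc_1$, $\psi\in\Xc_k$ and
$|\phi|,|\phi+\psi|\le\frac12$, then
\[
\Rc(\phi+\psi)-\Rc(\phi)+\Lc\psi\in S(m\eps^{k+1}/\rho).
\]
\end{lemma}
\begin{proof}
We have $\Dc U_0=-\ell^{\adp}\Lambda(x/\ell)$, where $\Lambda=\adp U_*-yP$. For $y\ge0$, Lemma
\ref{lem:profile} gives $|\Lambda^{(j)}|\le C_j\jy^{-1/g-j}$. For $y\le0$ there is a cancellation. By
\eqref{eq:ode} and \eqref{eq:asym},
\[
\Lambda'=-P\Big(\frac1g+\frac{yA}\gamma-yB\Big)=-P\Big(\frac{A\,h(-y)}g-yB\Big).
\]
So $|\Lambda^{(j+1)}|\le C_j\jy^{-\gamma'-j}$ for $y\le0$, and $\Lambda$ is bounded there. In view of
\eqref{eq:weights}, $\Dc U_0\in S(\rho p_0m)$. This is the first assertion.

Next, the rule for integrals and \eqref{eq:weights} give $\int_0^xp_0\psi\in S(\rho p_0m\eps^k)$, because
$2k>1/g$. Hence $p_0^{-1}\partial_t\int_0^xp_0\psi\in S(m\eps^{k+1}/\rho)$. The remaining terms are
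combinations of $A_0\psi$, $B_0\psi$ and $B_0\check\psi$, all of which belong to $S(m\eps^k/\rho)$. Their
coefficients are smooth functions of $(\phi,\check\phi,\psi,\check\psi)$ that vanish at the origin, and so
they belong to $S(\eps)$.
\end{proof}

\begin{lemma}\label{lem:lin}
Let $k\ge1$ and $E\in S(m\eps^k/\rho)$. The problem $\Lc\psi=E$, $\psi(t,0)=0$, has a solution
$\psi\in S(m\eps^k)$.
\end{lemma}
\begin{proof}
For each $t$, solve the linear system
\[
\psi_x=\frac g\gamma A_0\psi-gB_0\tilde\psi+E,\qquad
\tilde\psi_x=-\frac g\gamma B_0\tilde\psi+gA_0\psi-\check E,
\]
with zero data at $x=0$. The solution is smooth in $(t,x)$, and $\tilde\psi=\check\psi$ by uniqueness. It is
enough to estimate $\psi$ and $\check\psi$ for $x\ge0$. There, by \eqref{eq:table},
\[
|\psi|_x\le\frac C\rho\big(\mu^g|\psi|+|\check\psi|+\eps^k\big),\qquad
|\check\psi|_x\le\frac C\rho\big(\mu^g|\psi|+\mu^{\adp}\eps^k\big).
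\]
In the second inequality we dropped the nonpositive term $-\frac g\gamma B_0|\check\psi|$. Since $\mu$
decreases in $x$ and $g\ge2\adp$, the function $\sigma=|\check\psi|+\mu^{\adp}|\psi|$ satisfies
\[
\sigma_x\le C\,\frac{\mu^{\adp}}\rho\,(\sigma+\eps^k).
\]
The integral $\int_0^\infty\mu^{\adp}\rho^{-1}dx=\int_0^\infty\jy^{-1-\adp}dy$ is finite and independent of
$t$. Gronwall's lemma therefore yields
\[
\sigma\le C\int_0^x\frac{\mu^{\adp}\eps^k}\rho\le C\mu^{\adp}\eps^k .
\]
This means that $|\psi|\le Cm\eps^k$ on the whole strip.

The function $\Dc^i\psi$ solves the same problem. Its right-hand side consists of $\Dc^iE$ and of the terms
$(\Dc^lA_0)\Dc^{i-l}\psi$ and $(\Dc^lB_0)\Dc^{i-l}\check\psi$ with $l\ge1$. By induction and
\eqref{eq:weights}, these are bounded by $Cm\eps^k/\rho$. Hence $|\Dc^i\psi|\le C_im\eps^k$. The bounds on
the $x$-derivatives follow by differentiating the equation.
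\end{proof}

\begin{proposition}\label{prop:flat}
There exist smooth functions $U$, $V=\check U$ and $W$ on the strip such that $F^1,F^2,F^3$ are flat,
$\frac12p_0\le U_x\le\frac32p_0$, and
\begin{equation}\label{eq:close}
U-U_{\ell(t)}\in S(\ell^{\adp}\tau^{-2}),\qquad W-W_{\ell(t)}\in S(\ell^{1/g}\tau^{-2}).
\end{equation}
Moreover, $U_x=p_0$ where $|x|\ge\tau$.
\end{proposition}
\begin{proof}
Fix a smooth $\chi$ with $\chi=1$ on $[0,\frac12]$ and $\chi=0$ on $[1,\infty)$. The functions
$\chi(\eps/\delta)$ belong to $S(1)$, with constants independent of $\delta$.

Starting from $\phi_0=0$, we construct $\phi_k\in\Xc_1$ such that $\Rc(\phi_k)\in S(m\eps^{k+1}/\rho)$. Given
$\phi_{k-1}$, let $\psi\in S(m\eps^k)$ solve $\Lc\psi=\Rc(\phi_{k-1})$, as in Lemma \ref{lem:lin}. Set
\[
\psi_k=\chi(\eps/\delta_k)\,\psi\in\Xc_k,\qquad\phi_k=\phi_{k-1}+\psi_k .
\]
Since $\eps\le\delta_k$ on the support of $\psi_k$, we can choose $\delta_k\le1$ so small that
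\begin{equation}\label{eq:borel}
|\Dc^i\partial_x^j\psi_k|\le2^{-k-1}m\,\eps^{k-1}\rho^{-j}\qquad\text{for }i+j\le k .
\end{equation}
In particular $|\phi_k|\le\frac12$. The function $\Lc(\psi-\psi_k)$ belongs to $S(m\eps^k/\rho)$ and vanishes
where $\eps\le\delta_k/2$, so it also belongs to $S(m\eps^{k+1}/\rho)$. Lemma \ref{lem:res} then shows that
$\Rc(\phi_k)\in S(m\eps^{k+1}/\rho)$.

By \eqref{eq:borel}, the series $\phi=\sum_k\psi_k$ converges, $|\phi|\le\frac12$, and
$\phi-\phi_k\in\Xc_{k+1}$ for every $k$. Applying Lemma \ref{lem:res} once more, we get
$\Rc(\phi)\in S(m\eps^k/\rho)$ for every $k$. Define $U$ by \eqref{eq:ansatz}. By \eqref{eq:weights},
$F^1\in S(\ell^{\adp}\eps^k\rho^{-2})$, and so
\[
|\partial_t^i\partial_x^jF^1|\le C_{ijk}\,e^{-\adp/\tau}\,\tau^{-2i-2k}\,\rho^{2k-2-j}.
\]
Taking $2k\ge j+2$, we see that $F^1$ is flat, and so is $F^2=\check F^1$. Also,
$U-U_0\in S(\rho p_0m\eps)\subset S(\ell^{\adp}\tau^{-2})$, and $\phi=0$ where $|x|\ge\tau$.

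We now construct $W$. Let $W_0=W_{\ell(t)}$ and $w_0=\partial_xW_0\approx\mu^{1/g}/\rho$, so that
$w_0^{\pm1}\in S(w_0^{\pm1})$. Set
\[
\beta=H'(U_x)+H'(V_x)-(A_0-B_0)\in S(\eps/\rho).
\]
We have $\partial_xw_0=(A_0-B_0)w_0$ and $\partial_tW_0=xw_0/\tau^2$. For $W=W_0+\int_0^xw_0\,\omega$, this gives
\[
\frac{F^3}{w_0}=\frac x{\tau^2}+\beta+\frac1{w_0}\,\partial_t\!\int_0^xw_0\omega+\beta\omega-\omega_x .
\]
The first two terms belong to $S(\eps/\rho)$. If $\omega\in S(\eps^k)$ with $k\ge1$, then
$\int_0^xw_0\omega\in S(\rho w_0\eps^k)$, so the next two terms belong to $S(\eps^{k+1}/\rho)$. Finally,
$\int_0^x$ maps $S(\eps^k/\rho)$ into $S(\eps^k)$. Thus Lemmas \ref{lem:res} and \ref{lem:lin} hold for this
equation, with $m=1$ and $\Lc=\partial_x$. The iteration above produces $\omega\in S(\eps)$ such that
$F^3\in S(\ell^{1/g}\eps^k\rho^{-2-1/g})$ for every $k$. Hence $F^3$ is flat. Moreover,
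$W-W_0\in S(\mu^{1/g}\eps)\subset S(\ell^{1/g}\tau^{-2})$.
\end{proof}

\begin{proof}[End of the proof of Thm.~\ref{thm:blow}]
It remains to periodize the solution. Some care is needed, because $H$ need not be smooth at the origin. Let
$p=U_x$ and $\tau_0=\min\{\frac1{16},T\}$.

Consider first the region $\{|x|\ge\frac1{16},\ \tau\le\tau_0\}$, where $p=p_0$. There $\partial_tU$ and
$\partial_tW$ are flat, by \eqref{eq:close} and the bounds on $\partial_tU_0$ and $\partial_tW_0$. So $U$ and
$W$ extend smoothly to $t=0$. The same is true of $p^g$. Indeed, on the left $p$ is bounded away from zero, and
on the right $p^g=A_0$ is flat by \eqref{eq:table}.

Choose smooth nonnegative functions $\zeta(x)$, $\zeta_1(x)$ and $\vartheta(t)$ whose $g$-th powers are also
smooth, as is the case for the usual cut-offs built from $e^{-1/s}$. We require that:
\begin{itemize}
\item $\zeta=1$ on $[-\frac18,\frac18]$, and $\zeta$ is supported in $[-\frac14,\frac14]$;
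\item $\zeta_1$ is supported in $[\frac38,\frac58]$ and has integral one;
\item $\vartheta=0$ for $t\le-\tau_0$, and $\vartheta=1$ near $t=0$.
\end{itemize}
The function $\nu(t)=\int\zeta p=-\int\zeta'U$ is smooth and positive on $[-\tau_0,0]$; positivity at $t=0$
follows from \eqref{eq:limits}. On $\R/\mathbb Z$ define
\[
\bar U_x=\vartheta\,(\zeta p-\nu\zeta_1),\qquad \bar U(t,0)=\vartheta\,U(t,0),\qquad
\bar V(t,x)=\bar U(t,-x),\qquad \bar W=\vartheta\,\zeta\,W .
\]
This is consistent, since $\bar U_x$ has zero mean. The supports of $\zeta$ and $\zeta_1$ are disjoint, so
\[
H'(\bar U_x)=\vartheta^g\big(\zeta^gp^g-\nu^g\zeta_1^g\big),\qquad
H(\bar U_x)=\tfrac1\gamma\,\bar U_xH'(\bar U_x).
\]
Hence the residuals $\bar F^i$ of $(\bar U,\bar V,\bar W)$ are smooth for $t<0$, and smooth up to $t=0$ where
$|x|\ge\frac1{16}$. For $|x|\le\frac18$ and $t$ near $0$ they coincide with the flat functions $F^i$. Thus
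$\bar F^i\in C^\infty((-\infty,0]\times\R/\mathbb Z)$, and we extend them smoothly to $t>0$.

Apply Remark \ref{rem:lift} to $(\bar U,\bar V,\bar W)$, and translate time by $T$. We obtain a smooth $f$ and a
bounded solution $u$ of \eqref{eq:par}, smooth on $[0,T)\times\T^n$, with $u(0,\cdot)=0$. The limits as
$t\uparrow T$ follow from \eqref{eq:close} and \eqref{eq:limits}, and the symmetry follows from the definition of
$\bar V$. The gradient blows up because $U_x(t,0)\ge\frac12\ell^{-1/g}$. Finally, the functions $\Hc^i$ are locally
Lipschitz, so solutions with bounded gradient are unique. Any such solution on $[0,T]$ would coincide with $u$ on
$[0,T)$, which is impossible.
\end{proof}

\begin{thebibliography}{99}
\small

\bibitem{BBF} L. Beck, M. Bul\'i\v cek, J. Frehse, Old and new results in regularity theory for diagonal elliptic
systems via blowup techniques, \emph{J. Differential Equations} 259 (2015).

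\bibitem{BF84} A. Bensoussan, J. Frehse, Nonlinear elliptic systems in stochastic game theory, \emph{J. Reine
Angew. Math.} 350 (1984), 23--67.

\bibitem{BF02} A. Bensoussan, J. Frehse, Smooth solutions of systems of quasilinear parabolic equations,
\emph{ESAIM Control Optim. Calc. Var.} 8 (2002), 169--193.

\bibitem{BP} A. Bressan, F. S. Priuli, Infinite horizon noncooperative differential games, \emph{J. Differential
Equations} 227 (2006).

\bibitem{BS} A. Bressan, W. Shen, Small BV solutions of hyperbolic noncooperative differential games, \emph{SIAM J.
Control Optim.} 43 (2004).

\bibitem{CDLL} P. Cardaliaguet, F. Delarue, J.-M. Lasry, P.-L. Lions, \emph{The master equation and the convergence
problem in mean field games}, Princeton University Press, 2019.

\bibitem{Cirant} M. Cirant, On the improvement of H\"older seminorms in superquadratic Hamilton--Jacobi equations,
\emph{J. Funct. Anal.} 288 (2025).

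\bibitem{CG} M. Cirant, A. Goffi, On the problem of maximal $L^q$-regularity for viscous Hamilton--Jacobi equations,
\emph{Arch. Ration. Mech. Anal.} 240 (2021).

\bibitem{CR} M. Cirant, D. F. Redaelli, A priori estimates and large population limits for some nonsymmetric Nash
systems with semimonotonicity, arXiv:2406.10822.

\bibitem{CV} M. Cirant, G. Verzini, Local H\"older and maximal regularity of solutions of elliptic equations with
superquadratic gradient terms, \emph{Adv. Math.} 409 (2022).

\bibitem{CMZ} D. C\'ordoba, L. Mart\'inez-Zoroa, Blow-up for the incompressible 3D-Euler equations with uniform
$C^{1,\frac12-\epsilon}\cap L^2$ force, preprint, 2023.

\bibitem{DP} A. Dall'Aglio, A. Porretta, Local and global regularity of weak solutions of elliptic equations with
superquadratic Hamiltonian, \emph{Trans. Amer. Math. Soc.} 367 (2015).

\bibitem{FR} C. Frei, G. dos Reis, A financial market with interacting investors: does an equilibrium exist?,
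\emph{Math. Financ. Econ.} 4 (2011).

\bibitem{Friedman} A. Friedman, Stochastic differential games, \emph{J. Differential Equations} 11 (1972), 79--108.

\bibitem{IM} K. It\^o, H. P. McKean, \emph{Diffusion processes and their sample paths}, Springer, 1965.

\bibitem{Jackson} J. Jackson, On quasilinear parabolic systems and FBSDEs of quadratic growth, arXiv:2206.08334.

\bibitem{KS} I. Karatzas, S. E. Shreve, \emph{Brownian motion and stochastic calculus}, 2nd ed., Springer, 1991.

\bibitem{Kong} F. Kong, Endpoint maximal regularity for superquadratic Hamilton--Jacobi equations and applications to
ergodic mean-field games systems, arXiv:2608.25066.

\bibitem{KZ} F. Kong, X. Zeng, Maximal regularity and existence for superquadratic parabolic Hamilton--Jacobi
equations: the endpoint case, arXiv:2609.33798.

\bibitem{Lions} P.-L. Lions, Quelques remarques sur les probl\`emes elliptiques quasilin\'eaires du second ordre,
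\emph{J. Analyse Math.} 45 (1985).

\bibitem{QS} P. Quittner, Ph. Souplet, \emph{Superlinear parabolic problems}, 2nd ed., Birkh\"auser, 2019.

\bibitem{XZ} H. Xing, G. \v Zitkovi\'c, A class of globally solvable Markovian quadratic BSDE systems and
applications, \emph{Ann. Probab.} 46 (2018).

\end{thebibliography}

\end{document}
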